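\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\GG}{\mathbf G}
\newcommand{\HH}{\mathbf H}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\q}{\mathfrak q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
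\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{Averages of Gan--Gross--Prasad periods on noncompact quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nelson and Venkatesh evaluated an average of Gan--Gross--Prasad periods in arbitrary rank, assuming that the adelic quotients are compact. We treat noncompact quotients.

For unitary groups, and for $\SO_{n+1}\times\SO_n$ with $n\geq3$ other than the split $\SO_5\times\SO_4$, their formula persists once the continuous spectrum is counted. For $\GL_{n+1}\times\GL_n$ we obtain a second moment formula for Rankin--Selberg $L$-functions with two main terms. The main new ingredient is a polynomial bound for the mass of microlocalized cusp forms in the cusps, proved by induction on the frequency.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

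Nelson and Venkatesh \cite{NV} combined the orbit method with Ratner's theorem to evaluate moments in families of arbitrarily large degree. They require the groups to be anisotropic, yet quasi-split at an archimedean place. This excludes the general linear group. Over $\Q$, it also excludes all quadratic forms in five or more variables and all hermitian forms in three or more.

This paper extends their theorem to isotropic groups.

\subsection{Overview of results}
Let $(\GG,\HH)$ be a form of $(\SO_{n+1},\SO_n)$ or $(\mathrm U_{n+1},\mathrm U_n)$ over a number field, and fix a cuspidal representation $\Pi$ of $\GG$. For an automorphic representation $\Sigma$ of $\HH$, the branching coefficient $\cL(\Pi,\Sigma)$ is the ratio of the squared global period to its local analogue. The Ichino--Ikeda conjecture identifies it with a normalized central $L$-value.

Let $\mathcal F_h$ be the family of locally distinguished $\Sigma$ whose archimedean parameters lie in a dilate $h^{-1}\Omega$, and whose components at the auxiliary places lie in a fixed set $\Omega'$. For anisotropic $\GG$, the main theorem of \cite[\S31]{NV} states that
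\begin{equation}\label{half}
\lim_{h\to0}\frac1{|\mathcal F_h|}\sum_{\Sigma\in\mathcal F_h}\cL(\Pi,\Sigma)=\frac12 .
\end{equation}
There $|\mathcal F_h|\sim2h^{-d}\vol(\Omega)\vol(\Omega')$, where $2d$ is the dimension of the nilcone. Our first result (Theorem \ref{mainA}) may be summarized as follows.

\begin{thmA}
Keep the hypotheses of \cite{NV}, except that of anisotropy. In the orthogonal case, assume that $n\geq3$ and that $\HH$ is not the split $\SO_4$. Then
\[
\lim_{h\to0}h^d\Bigl(\sum_{\Sigma\in\mathcal F_h}\cL(\Pi,\Sigma)+\text{\rm continuous spectrum}\Bigr)=\vol(\Omega)\vol(\Omega').
\]
If $\HH$ is anisotropic, or if the family is supercuspidal at some place, then \eqref{half} holds as it stands.
\end{thmA}

For $(\GL_{n+1},\GL_n)$, the smaller quotient has infinite volume and the answer changes. We state here the unramified case of Theorem \ref{mainB}.

\begin{thmB}
Let $n\geq2$. Let $\Pi$ be a unitary cuspidal representation of $\GL_{n+1}$ over $\Q$, unramified at all primes and tempered at infinity. Write
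\[
\mathcal Z(s)=\frac{L(1+s,\Pi\times\Pi^\vee)}{\zeta((n+1)(1+s))}=\frac{r_{-1}}s+r_0+O(s).
\]
Let $k$ be a smooth compactly supported function on the set of infinitesimal characters of $\GL_n(\R)$ with distinct nonzero eigenvalues. As $T\to\infty$,
\begin{multline*}
\int k\Bigl(\frac{\lambda_\Sigma}T\Bigr)\,\bigl|L(\tfrac12,\Pi\times\Sigma^\vee)\bigr|^2\frac{d\Sigma}{\ell(\Sigma)}\\
=\int k\Bigl(\frac{\lambda_\sigma}T\Bigr)\bigl(r_{-1}\log C(\sigma)+2r_0\bigr)\,d\sigma+o\bigl(T^{n(n+1)/2}\bigr).
\end{multline*}
\end{thmB}

On the left, $\Sigma$ runs over the generic spectrum of $\GL_n$ of level one. The harmonic weight $\ell(\Sigma)$ is proportional to $L(1,\Sigma,\Ad)$ for cuspidal $\Sigma$. On the right, $d\sigma$ is Plancherel measure for $\GL_n(\R)$, and $C(\sigma)\asymp T^{n(n+1)}$ is the analytic conductor, normalized as in \eqref{cond}.

These results fall short of the ideal statement in two ways. One orthogonal pair is missing, for the reason given at the end of \S\ref{sec:linear}. Also, we do not prove in general that the continuous spectrum is negligible, although this does hold for $\GL_3\times\GL_2$ in level one (\S\ref{sec:cuspidal}). As in \cite{NV}, we obtain no rate of convergence.

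\subsection{Compatibility with the moment conjectures}
The recipe of \cite{CFKRS} predicts that the second moment with total shift $s$ has density $\mathcal Z(s)+C^{-s}\mathcal Z(-s)$. As $s\to0$, this tends to $r_{-1}\log C+2r_0$, in agreement with Theorem B.

\subsection{Strategy}
The averages are integrals over $\HH(F)\backslash\HH(\A)$ of the $L^2$-mass of vectors in $\Pi$ microlocalized near $\xi_0/h$, with $\xi_0$ regular nilpotent. This mass is nearly invariant under the centralizer $U$ of $\xi_0$. On a noncompact quotient, such invariance does not prevent the mass from lying high in a cusp.

We use in addition the torus element $a_t$ that multiplies $\xi_0$ by $t$. For $u\in U$, the element $a_tu$ carries frequency $1/h$ to frequency $t/h$. We construct a height function that is contracted on average by the elements $a_tu$. Induction on the frequency then bounds the mean height, uniformly in $h$. Cuspidality enters by making the mean height finite at the start of the induction.

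This bound prevents escape of mass and excludes the extra measures allowed by Ratner's theorem. It also permits integration over the noncompact orbit of $\HH$, provided that the height grows fast enough. Part \ref{part1} secures the necessary exponents.

\subsection{Comparison with other work}
\begin{enumerate}[(i)]
\item From \cite{NV} we take the operator calculus, the asymptotics of relative characters, the approximation of families and the application of Ratner's theorem. Thickening of periods goes back to Bernstein and Reznikov \cite{BR}.
\item Contracted height functions were introduced by Eskin, Margulis and Mozes \cite{EMM}. Concave sequences of exponents appear in \cite{KKLM}.
\item For $n=1$, the formula of Theorem B goes back to Good \cite{Go}. For $n=2$, Young \cite{Yo} proved the upper bound $O(T^{3+\eps})$ for Maass forms.
\item Asymptotics with weights adapted to the conductor are known for $\GL_n\times\GL_n$ \cite{Ja,DJN}, for a mixed moment \cite{JN1}, and when the form on the larger group varies \cite{JN2}. Nelson \cite{N1,N2} proved subconvex bounds for individual $L$-values, including in noncompact settings.
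\end{enumerate}

\subsection{General notation and conventions}
We follow the notation of \cite{NV}. The parameter $h\in(0,1]$ tends to zero. Implied constants may depend on the groups, on $\Pi$, and on fixed symbols and vectors. The letter $\delta$ denotes a small positive constant.

\section{Setting}

\subsection{Groups and assumptions}\label{sec:setting}
Let $V$ be a vector space of dimension $N=n+1$ over a number field $E$. We consider three cases.
\begin{itemize}
\item \emph{Orthogonal:} $E=F$, $\GG=\SO(V)$ and $N\geq4$.
\item \emph{Unitary:} $E/F$ is quadratic, $\GG=\mathrm U(V)$ and $N\geq2$.
\item \emph{Linear:} $E=F=\Q$, $(\GG,\HH)=(\GL_N,\GL_n)$ and $N\geq3$.
\end{itemize}
We call the first two cases \emph{classical}. There $\HH$ is the stabilizer of a non-isotropic vector $e$, and $\kappa$ denotes the Witt index of $e^\perp$. We exclude the orthogonal case $(N,\kappa)=(5,2)$.

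Write $[H]=\HH(F)\backslash\HH(\A)$. Define $[G]$ likewise, dividing also by the center in the linear case. In the classical cases we use Tamagawa measures, so both quotients have volume $2$.

Fix an archimedean place $\q$ and a large enough finite set of places $R$, as in \cite[\S25]{NV}. Put $G=\GG(F_\q)$ and $H=\HH(F_\q)$. Let $\Pi$ be a unitary cuspidal representation of $\GG$, unramified outside $R$. Its smooth vectors that are spherical outside $R$ form a representation $\Pi_R=\pi\otimes\pi'$, with $\pi=\Pi_\q$. We retain the remaining assumptions of \cite[\S25.7]{NV}:
\begin{itemize}
\item $\pi$ and $\pi'$ are tempered;
\item $G$ is quasi-split and $\pi$ is generic;
\item $\GG$ is compact at the archimedean places other than $\q$.
\end{itemize}
The anisotropic case being known, we suppose that $\GG$ is isotropic. Then $\q$ is the only archimedean place of $F$. Put $\nu=[F_\q:\R]$.

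\subsection{The operator calculus}\label{sec:calculus}
We identify $\mathfrak g^\wedge$ with $\mathfrak g$ by the trace form. Let $\cN$ be the nilcone. Its regular part $\cN_\reg$ has dimension $2d$ and carries the symplectic measure $\omega$, which is homogeneous of degree $d$. Let $\cO\subseteq\cN_\reg$ be the limit orbit of $\pi$.

An $h$-dependent operator is \emph{negligible} if, for every $s$, it maps the Sobolev space $\pi^{-s}$ to $\pi^s$ with norm $O(h^s)$. We write $\equiv$ for equality modulo such operators. The assignment $a\mapsto\Op_h(a)$ has the following properties \cite[\S\S5, 8, 10.1, 12.3]{NV}.
\begin{enumerate}[(i)]
\item Real functions give self-adjoint operators, and polynomials give their symmetrizations. A smooth function that is constant outside a compact set gives an operator of norm $O(1)$.
\item $\Op_h(a)\Op_h(b)$ has an asymptotic expansion $\sum_jh^j\Op_h(a\star^jb)$. The $\star^j$ are bidifferential operators, and $a\star^0b=ab$. Modulo negligible operators, one may therefore divide $\Op_h(a)$ by $\Op_h(b)$ if $a\in C_c^\infty$ and $b\neq0$ on $\supp a$.
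\item For $a\in C_c^\infty$, we have $\pi(g)\Op_h(a)\pi(g)^{-1}\equiv\Op_h(g\cdot a)$, uniformly for $g$ in compact sets. The infinitesimal form of this also holds.
\item For $a\in C_c^\infty$, we have $h^d\tr\Op_h(a)^2\to\int_\cO a^2\,d\omega$.
\end{enumerate}
For real $a\in C_c^\infty$, it follows that
\begin{equation}\label{loc}
\Op_h(a)\equiv0\ \text{ if }\ \cN\cap\supp a=\emptyset,
\qquad
\|\Op_h(a)\|\leq\sup_\cN|a|+o(1).
\end{equation}
Indeed, $\cN$ is the zero set of an invariant polynomial $p$, and $\Op_h(p)$ is a scalar $c_h=O(h)$. Division by $p-c_h$ gives the first assertion. For the second, let $M>\sup_\cN|a|$. After truncation we may assume that $|a|<M$ everywhere, and then $M^2-\Op_h(a)^2=\Op_h(\sqrt{M^2-a^2})^2+O(h)$.

From now on, a \emph{symbol} is a real-valued element of $C_c^\infty(\mathfrak g^\wedge_\reg)$.

\part{Contracted height functions}\label{part1}

\section{Averages over the centralizer of a regular nilpotent}\label{sec:linear}

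\subsection{Setup and statement}
Fix $\xi_0\in\cN_\reg$ and complete it to an $\mathfrak{sl}_2$-triple. Let $a_t$ ($t>0$) be the corresponding one-parameter subgroup with $\Ad(a_t)\xi_0=t\xi_0$. A vector has \emph{weight} $w$ if $a_t$ multiplies it by $t^w$. The unipotent radical $U$ of the centralizer of $\xi_0$ is abelian; write $\mathfrak u$ for its Lie algebra. Fix a ball $U_1\subset U$ about the identity, with its Haar probability measure.

Give $V_\infty=V\otimes_\Q\R$ a Euclidean norm. For a real subspace $W$, let $\|g\|_W$ be the factor by which $g\in G$ multiplies volumes on $W$. For $t\geq2$, put
\[
I(s,W)=\int_{U_1}\|a_tu\|_W^{-s}\,du .
\]
In the classical cases, an \emph{isotropic $k$-plane} is a free $E\otimes\R$-submodule of $V_\infty$ of rank $k\geq1$ on which the form vanishes. These form a compact family.

\begin{proposition}\label{contract}
The following bounds hold uniformly in $W$, with $\delta=\delta(s)>0$.
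\begin{enumerate}[(i)]
\item In the linear case, let $1\leq k=\dim W\leq n$. Then $I(s/k,W)\ll t^{-\delta}$ for $0<s<n+n/(N-k)$.
\item In the classical cases, let $W$ be an isotropic $k$-plane. Then $I(s,W)\ll t^{-\delta}$ for $0<s<1$. If $k\leq\kappa$, this holds for $0<s<s_0$, with some $s_0>1$.
\end{enumerate}
\end{proposition}

\subsection{The case of vectors}
Put
\[
J(s,v)=\int_{U_1}\|a_tuv\|^{-\nu s}\,du,\qquad J(s)=\sup_{\|v\|=1}J(s,v).
\]
We write $A\preceq B$ for $A\ll B(\log t)^{O(1)}$.

\begin{lemma}\label{vectors}\leavevmode
\begin{enumerate}[(a)]
\item In the linear and unitary cases, $J(n)\preceq t^{-\nu n/2}$.
\item For $\SO_{2r+1}$ with $r\geq1$, we have $J(r)\preceq1$ and $J(r-1)\preceq t^{-\nu(r-1)}$. There is $c>0$ such that $J(r,v)\preceq t^{-\nu/4}$ for all unit vectors $v$ whose component of weight $-r$ has norm at most $c$.
\item For $\SO_{2r}$, we have $J(r-1)\preceq t^{-\nu/4}$ if $r\geq3$, and $J(2)\preceq1$ if $r=2$.
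\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_0\neq0$, and let $v_*$ be its nonzero component of lowest weight, say $w$. Suppose that $Z_1,\dots,Z_m\in\mathfrak u$ have weights $i_1,\dots,i_m$, that $m\leq s$, and that the vectors $Z_lv_*$ are independent over $F_\q$. Choose $F_\q$-linear functionals $\phi_l$ dual to these vectors, with $\phi_l$ factoring through the weight space of weight $w+i_l$.

When the indices are ordered by weight, the matrix $(\phi_l(Z_{l'}v_0))$ is unitriangular. So $u\mapsto(\phi_l(uv))_l$ is a submersion for $(u,v)$ near $(1,v_0)$. For such $(u,v)$ we also have $\|a_tuv\|\gg t^w(1+\sum_lt^{i_l}|\phi_l(uv)|)$. The integral of $\|a_tuv\|^{-\nu s}$ over $u$ near $1$ is therefore
\[
\ll t^{-\nu sw}\prod_l\int_{y\in F_\q,\,|y|\ll1}\frac{dy}{(1+t^{i_l}|y|)^{\nu}}\preceq t^{-\nu\Gamma},
\qquad\Gamma:=sw+\sum_li_l .
\]
By compactness of $U_1$ and of the unit sphere, it remains to choose the $Z_l$ for each $v_*$ so that $\Gamma$ is large enough.

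(a) Here $w=n/2-m$ with $0\leq m\leq n$. The algebra $\mathfrak u$ contains a multiple of $\xi_0^i$ by an element of $E^\times$, for each $i\geq1$. Taking $i=1,\dots,m$ gives $\Gamma=((n-m)^2+m)/2\geq n/2$.

(b) Write $w=j-r$. We may use $\xi_0,\xi_0^3,\dots,\xi_0^{2m-1}$, where $m=r-\lfloor j/2\rfloor$. For $s=r$, this gives $\Gamma=r(j-r)+m^2\geq j^2/4$. Since $U$ preserves the component of weight $-r$, both claims with $s=r$ follow.

Now let $s=r-1$. If $j\leq1$, we discard $\xi_0$ and get $\Gamma\geq r-1$. If $j\geq2$, then $m\leq s$ and $\Gamma\geq j^2/4+r-j\geq r-1$.

(c) Put $\rho=r-1$ and $s=\max(\rho,2)$. Under $\mathfrak{sl}_2$ we have $V_\infty=V^\circ\oplus F_\q v^\flat$, with $V^\circ$ irreducible of dimension $2\rho+1$. Besides the odd powers of $\xi_0$, the algebra $\mathfrak u$ contains an element $Z^\flat$ of weight $\rho$. It sends a lowest weight vector to $v^\flat$, and $v^\flat$ to a highest weight vector.
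\begin{itemize}
\item If $w>0$, the empty choice gives $\Gamma\geq1$.
\item If $w=0$, one of $\xi_0,Z^\flat$ does not kill $v_*$, and $\Gamma\geq1$.
\item If $-\rho<w<0$, the choice made in (b) gives $\Gamma\geq1/4$.
\item If $w=-\rho\leq-2$, the choice $\xi_0^3,\dots,\xi_0^{2\rho-1},Z^\flat$ gives $\Gamma=\rho-1$.
\item If $w=-\rho=-1$, the choice $\xi_0,Z^\flat$ gives $\Gamma=0$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Proposition \ref{contract}}
Let $\dim_\R W=\nu m$, and give the unit sphere $S(W)$ its probability measure. Computing the volume of $\{v\in W:\|gv\|\leq1\}$ in polar coordinates gives
\begin{equation}\label{polar}
\|g\|_W^{-1}=\int_{S(W)}\|gv\|^{-\nu m}\,dv .
\end{equation}
By Jensen's inequality,
\begin{equation}\label{jensen}
I(s/m,W)\leq J(s)\qquad(s\geq m).
\end{equation}
By H\"older's inequality, $\log I(s,W)$ is convex in $s$. Also $I(0,W)=1$ and $I(s,W)\ll t^{O(1)}$. Power decay at one exponent thus implies it at all smaller positive exponents, and at slightly larger ones.

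In case (i), we have $\|a_tu\|_W\gg t^{-k(N-k)/2}$. For $s\geq n$, this gives
\[
I(s/k,W)\ll t^{(s-n)(N-k)/2}J(n),
\]
and Lemma \ref{vectors}(a) applies.

We turn to (ii), and first prove power decay for small $s$, using an observation of Shah \cite{Sh}. An isotropic $k$-plane is never $\mathfrak{sl}_2$-stable. So if $\mathbf w$ is a unit vector in the top exterior power of $W$, then some $\xi_0^i\mathbf w$ has a nonzero component of positive weight. Hence the positive weight part $P(u)$ of $u\mathbf w$ is a nonzero polynomial in $u$. By compactness and the Remez inequality, $\int_{U_1}\|P(u)\|^{-s}du\ll1$ for small $s$, uniformly in $W$. Since $\|a_tu\|_W\gg t^{1/2}\|P(u)\|$, the claim follows.

By convexity, a bound $I(s_1,W)\preceq1$ now gives power decay for $0<s<s_1$. Thus \eqref{jensen} and Lemma \ref{vectors} settle the unitary case with $2k\leq n$, and the orthogonal case with $k<r:=\lfloor N/2\rfloor$. Three cases remain.

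\emph{Unitary, $2k=N$.} Here $k>\kappa$, and $I(1,W)\leq J(N)\ll t^{\nu n/2}J(n)\preceq1$.

\emph{Orthogonal, $N=2r+1$, $k=r$.} We have $I(1,W)\leq J(r)\preceq1$, which suffices unless $\kappa=r$. In that event $r\geq3$, and we show that $I(1,W)\ll t^{-\delta}$. By \eqref{polar} and Lemma \ref{vectors}(b), we may assume that some $v\in S(W)$ has a component of weight $-r$ of norm at least $c$.

Put $Q_j(v)=\langle v,\xi_0^{2j}v\rangle$, so that $Q_j(a_tuv)=t^{-2j}Q_j(v)$. We claim that $Q_1$ and $Q_{r-2}$ do not both vanish on $W$. Otherwise they vanish on $W_0=\lim_{t\to0}a_tW$. This is a maximal isotropic subspace spanned by weight vectors. Its weights include $-r$ and one of $\pm(r-2)$. But $Q_1$ pairs the weights $-r$ and $r-2$ nontrivially, while $Q_{r-2}$ is nonzero in weight $-(r-2)$. This proves the claim.

By compactness, it follows that $\max(|Q_1(v)|,|Q_{r-2}(v)|)\geq1/t$ outside a subset of $S(W)$ of measure $O(t^{-\delta})$. On that subset we use $J(r)\preceq1$. Outside it, $\|a_tuv\|\gg t^{3/2-r}$ for every $u$, so
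\[
J(r,v)\ll t^{\nu(r-3/2)}J(r-1)\preceq t^{-\nu/2}.
\]
We conclude by \eqref{polar}.

\emph{Orthogonal, $N=2r$, $k=r$.} Here $k>\kappa$. Write $U=U^\circ\exp(F_\q Z^\flat)$ with $U^\circ\subset\SO(V^\circ)$, and absorb the second factor into $W$. No isotropic $r$-plane lies in $V^\circ$, so the $v^\flat$-coordinate has norm $\gg1$ on $W$. This coordinate is $\SO(V^\circ)$-invariant. Hence $\|g\|_W\gg\|g\|_{W\cap V^\circ}$ for $g\in\SO(V^\circ)$. Now \eqref{jensen} and Lemma \ref{vectors}(b), applied to $V^\circ$, give $I(1,W)\preceq1$.\qed

\begin{remark}
For $\SO_5$, let $W$ be the sum of the weight spaces of weights $-2$ and $1$. It is preserved by $\xi_0^3$, so $\|a_tu\|_W\asymp t^{-\nu}$ on a set of measure $\asymp t^{-\nu}$. Thus $I(1,W)\gg1$. This is why we exclude $(N,\kappa)=(5,2)$.
\end{remark}

\section{The height function}

\subsection{Lattices}
Fix a lattice $\Lambda\subset V$ stable under the integers of $E$. In the classical cases we require $e\in\Lambda$. For $x\in\GG(\A)$, put
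\[
\Lambda_x=x_\infty^{-1}(V\cap x_f\widehat\Lambda)\subset V_\infty .
\]
In the linear case we take $\Lambda=\Z^N$ and rescale $\Lambda_x$ to have covolume one.

Let $\lambda_k(x)$ be the least radius of a ball containing $k$ vectors of $\Lambda_x$ independent over $E$. Let $\alpha_k(x)^{-1}$ be the least covolume of $\Lambda_x\cap W$, where $W$ runs over the rational subspaces of $E$-dimension $k$. By Minkowski's theorem,
\[
\alpha_k\asymp(\lambda_1\cdots\lambda_k)^{-[E:\Q]}.
\]
In the classical cases, $\Lambda_x$ is commensurable with its dual, with bounded index. Hence $\lambda_k\lambda_{N+1-k}\asymp1$ and $\alpha_k\asymp\alpha_{N-k}$. Moreover, the form takes values in a fixed fractional ideal on $\Lambda_x$, so two lattice vectors are orthogonal if the product of their lengths is small enough.

\subsection{Definition and contraction}
Fix a small $\eta>0$. Put $\beta_0=\beta_N=0$. For $0<k<N$, define
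\begin{align*}
\text{(classical)}\quad&\beta_k=1+\eta\log\frac{\min(k,N-k)}{\kappa+1/2},&&\hgt=\sum_{1\leq k\leq N/2}\alpha_k^{1/\beta_k};\\
\text{(linear)}\quad&\beta_k=\frac kN+\eta k(3-2k),&&\hgt=\sum_{k=1}^n\bigl(\alpha_k^{1/\beta_k}+\alpha_{N-k}^{1/\beta_k}\bigr).
\end{align*}
In both cases $2\beta_k>\beta_{k-1}+\beta_{k+1}$. For $\eta$ small enough, Proposition \ref{contract} gives power decay of $I(1/\beta_k,W)$ for the $k$-planes $W$ to which it applies.

The function $\hgt$ is proper on $[G]$, and $\hgt(xg)\asymp\hgt(x)$ for $g$ in a compact set. There is $\theta<1$ such that
\begin{align}
\text{(classical)}\qquad&\alpha_k\ll\hgt^\theta\quad(k\leq\kappa),\label{domcl}\\
\text{(linear)}\qquad&\alpha_1^2+\alpha_n^2+\alpha_2^{N/2}+\alpha_{n-1}^{N/2}\ll\hgt^\theta .\label{domlin}
\end{align}

\begin{proposition}\label{margulis}
For each $\eps>0$ there are $t\geq2$ and $C>0$ such that, for all $x\in[G]$,
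\[
\int_{U_1}\hgt(x(a_tu)^{-1})\,du\leq\eps\hgt(x)+C .
\]
\end{proposition}

\begin{proof}
The lattice attached to $x(a_tu)^{-1}$ is $a_tu\Lambda_x$. Take $t$ large, and then $L$ large in terms of $t$. Consider a term $\alpha_k^{1/\beta_k}$ of $\hgt$.

Suppose that $\lambda_{k+1}(x)\geq L\lambda_k(x)$. Let $W$ be the $E\otimes\R$-span of the lattice vectors of length at most $\lambda_k(x)$. Every other rational subspace of this dimension has covolume $\gg L$ times that of $W$. Hence
\[
\alpha_k(x(a_tu)^{-1})=\alpha_k(x)\|a_tu\|_W^{-1}\qquad(u\in U_1).
\]
In the classical cases $k\leq N/2$, so $\lambda_k^2\ll1/L$ and $W$ is isotropic. By Proposition \ref{contract}, the term has average $O(t^{-\delta}\hgt(x))$.

Otherwise $\alpha_k^2\ll_L\alpha_{k-1}\alpha_{k+1}$. Since $\alpha_j\ll\hgt^{\beta_j}$ for every $j$, the term is then $O_{t,L}(\hgt(x)^{\theta'})$, where $\theta'=(\beta_{k-1}+\beta_{k+1})/2\beta_k<1$. This is also acceptable.

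The terms $\alpha_{N-k}^{1/\beta_k}$ in the linear case are handled by passing to the dual lattice.
\end{proof}

\part{Limit states on noncompact quotients}

\section{Mass in the cusps}

\subsection{Setup}
Fix a unit vector $v'\in\pi'$. For $x\in\GG(\A)$, define $\delta_x\in\pi^{-\infty}$ by $(v\otimes v')(x)=\langle v,\delta_x\rangle$. Cusp forms decay rapidly \cite[I.2]{MW}: for each $M$ there is $s$ such that
\begin{equation}\label{rapid}
\|\delta_x\|_{\pi^{-s}}\ll\hgt(x)^{-M}.
\end{equation}
For a symbol $a$, put
\[
\Phi_h^a(x)=h^d\|\Op_h(a)\delta_x\|^2=h^d\sum_v|(\Op_h(a)v\otimes v')(x)|^2,
\]
where $v$ runs over an orthonormal basis of $\pi$. Then $\int_{[G]}\Phi_h^a\to\int_\cO a^2\,d\omega$.

By \eqref{rapid}, a negligible operator contributes $O(h^M\hgt(x)^{-M})$ for every $M$. We suppress such errors in pointwise statements. For example, $\Phi_h^{g\cdot a}(x)=\Phi_h^a(xg)$.

\subsection{A comparison lemma}

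\begin{lemma}\label{compare}
Let $(a_z)$ and $(b_z)$ be continuous families of symbols, parametrized by compact probability spaces. Let $S$ be the intersection of $\cN$ with the closure of $\bigcup_z\supp a_z$. Suppose that $\int a_z^2\,dz\leq C$ on $\cN$, and that $q:=\int b_z^2\,dz\geq c$ on $S$, where $c,C>0$. Then, for small enough $h$,
\[
\int\Phi_h^{a_z}\,dz\leq\frac{5C}c\int\Phi_h^{b_z}\,dz .
\]
\end{lemma}

\begin{proof}
Define operators from $\pi$ to spaces of $\pi$-valued $L^2$-functions by $Av=(\Op_h(a_z)v)_z$ and $Bv=(\Op_h(b_z)v)_z$. Choose a symbol $0\leq\chi\leq1$ that equals $1$ near $S$ and is supported where $q>c/2$.

We have $B^*B\equiv\Op_h(q+O(h))$. By division, $\Op_h(\chi)\equiv QB^*B$ with $Q=\Op_h(\chi/q+O(h))$. Now \eqref{loc} gives $A\equiv A\Op_h(\chi)\equiv(AQB^*)B$, and
\[
\|AQB^*\|^2\leq\|A^*A\|\,\|QB^*BQ^*\|\leq2C/c+o(1).
\]
We conclude by applying these operators to $\delta_x$.
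\end{proof}

In particular, suppose that $b\neq0$ on $\supp a$. Let $D$ be in the universal enveloping algebra, and let $\mathcal B\subset G$ be a compact neighborhood of the identity. The lemma, equivariance and Cauchy--Schwarz give
\begin{equation}\label{smooth}
|D\Phi_h^a|\ll\Phi_h^b,\qquad\Phi_h^a(x)\ll\int_{\mathcal B}\Phi_h^b(xg)\,dg .
\end{equation}

\subsection{Induction on the frequency}

\begin{theorem}\label{tail}
For each symbol $a$, the mean height $M_h(a):=\int_{[G]}\Phi_h^a\hgt$ is bounded as $h\to0$.
\end{theorem}

\begin{proof}
By Lemma \ref{compare}, it suffices to treat, for each $\xi_0\in\cN_\reg$, one symbol that is nonzero at $\xi_0$. Fix a small neighborhood $\mathcal V$ of $\xi_0$ whose closure meets $\cN$ only in $G\xi_0$. Call a symbol $c$ \emph{normalized} if it is supported in $\mathcal V$ and $\int_{G\xi_0}c^2\,d\omega=1$.

Let $\mathcal B$ be a ball in $G$, and let $\xi$ lie in a compact subset of $G\xi_0$. The map $g\mapsto g^{-1}\xi$ is a submersion onto $G\xi_0$. It pushes Haar measure on $\mathcal B$ forward to a measure with bounded density against $\omega$. If $\mathcal B$ is large enough, this density is bounded below on $\mathcal V\cap\cN$. Thus $\int_{\mathcal B}(g\cdot c)^2(\xi)\,dg$ is bounded above, and for large $\mathcal B$ also below, by constants independent of the normalized symbol $c$.

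Now let $c$ be normalized, and let $(c_u)_{u\in U_1}$ be a continuous family of normalized symbols. Apply Lemma \ref{compare} to the family $g\cdot c$, with $g$ in a fixed ball, and the family $g\cdot c_u$, with $g$ in a larger fixed ball. Integrating against $\hgt$ gives, for small enough $h$,
\begin{equation}\label{uniform}
M_h(c)\leq C_0\int_{U_1}M_h(c_u)\,du+O(1).
\end{equation}
The constant $C_0$ is independent of the symbols. Only the term $O(1)$ and the threshold for $h$ depend on them.

Choose $t$ as in Proposition \ref{margulis}, with $\eps=1/(2C_0)$. Choose a normalized $c$ with $c(\xi_0)\neq0$, and put
\[
c_u(\xi)=t^{d/2}(a_tu\cdot c)(t\xi).
\]
The map $\xi\mapsto t^{-1}a_tu\xi$ fixes $\xi_0$, and $\omega$ is homogeneous of degree $d$. So every $c_u$ is normalized if the support of $c$ is small enough. By the definition of the rescaling, $\Op_{h/t}(c_u)=t^{d/2}\Op_h(a_tu\cdot c)$, whence
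\[
\Phi_{h/t}^{c_u}(x)=\Phi_h^c(xa_tu).
\]
From \eqref{uniform} and Proposition \ref{margulis} we get, for $h\leq h_0$,
\[
M_{h/t}(c)\leq C_0\int_{[G]}\Phi_h^c(x)\int_{U_1}\hgt(x(a_tu)^{-1})\,du\,dx+O(1)\leq\tfrac12M_h(c)+O(1).
\]
By \eqref{rapid}, $M_h(c)$ is bounded for $h_0/t\leq h\leq h_0$. Iteration completes the proof.
\end{proof}

\section{Equidistribution}

\subsection{Limit states}
The construction of limit states in \cite[\S26]{NV} is local on $[G]$, apart from the conservation of total mass. Theorem \ref{tail} supplies the latter. So every sequence $h\to0$ has a subsequence along which, for each symbol $a$, the functions $\Phi_h^a$ converge locally uniformly to a smooth function $\Phi^a$ with
\[
\Phi^a(x)\,dx=\int_\cO a(\xi)^2\,m_\xi\,d\omega(\xi).
\]
The $m_\xi$ are probability measures on $[G]$, invariant under the center. The measure $m_{g\xi}$ is the image of $m_\xi$ under $x\mapsto xg^{-1}$.

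\subsection{Application of Ratner's theorem}

\begin{proposition}\label{ratner}
Each $m_\xi$ is invariant under the image in $\GG(\A)$ of the adelic points of the simply connected cover of the derived group.
\end{proposition}

\begin{proof}
Let $\xi_0\in\cO$, so that $m_{\xi_0}$ is $U$-invariant. Take a normalized symbol $c$ as above. For $t>0$, the symbol $c^t(\xi)=t^{-d/2}c(\xi/t)$ satisfies $\Phi_h^{c^t}=\Phi_{h/t}^c$. By Theorem \ref{tail}, the integral of $c(\xi)^2m_{t\xi}(\hgt)$ against $\omega$ is bounded independently of $t$. By equivariance,
\begin{equation}\label{allt}
\int\hgt(xa_t^{-1})\,dm_{\xi_0}(x)=m_{t\xi_0}(\hgt)\ll1\qquad\text{for all }t>0 .
\end{equation}

Call $x$ \emph{singular} if $x_\infty Ux_\infty^{-1}$ lies in a proper $F$-parabolic subgroup $\mathbf P$. In that case, $x_\infty^{-1}\mathbf Px_\infty$ contains the unique Borel subgroup containing $\exp\xi_0$. This Borel subgroup therefore preserves a proper nonzero subspace $W$ that is rational for $\Lambda_x$, and isotropic in the classical cases. The top exterior power of $W$ is a highest weight line for $\mathfrak{sl}_2$. Its weight is positive, because $W$ is not $\mathfrak{sl}_2$-stable. Hence $\hgt(xa_t^{-1})\to\infty$ as $t\to0$. By \eqref{allt} and Fatou's lemma, the singular points form an $m_{\xi_0}$-null set.

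Now divide by the center and by an open compact subgroup, so as to work on finitely many arithmetic quotients $\Gamma\backslash G$. By Ratner's theorem \cite{Ra}, each $U$-ergodic component of $m_{\xi_0}$ is the invariant measure on a closed orbit $xS$, with $S\supseteq U$ connected. Let $\mathbf S$ be the Zariski closure of $\Gamma\cap xSx^{-1}$ in $\mathrm{Res}_{F/\Q}\GG$.

It is shown in \cite[\S27.3]{NV} that $\mathbf S$ is connected and contains $xSx^{-1}$, and that if $\mathbf S$ is reductive, then $S$ is the identity component $G^+$. Compactness of the quotient is used there only to prove that $\mathbf S$ is reductive. If $\mathbf S$ is not reductive, then it lies in a proper rational parabolic subgroup, by the theorem of Borel and Tits \cite{BT}. All points of $xS$ are then singular.

Hence $m_{\xi_0}$ is $G^+$-invariant. Strong approximation finishes the proof.
\end{proof}

\subsection{Integration over $[H]$}

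\begin{theorem}\label{period}
In the classical cases, $\lim_{h\to0}\int_{[H]}\Phi_h^a=\int_\cO a^2\,d\omega$ for every symbol $a$.
\end{theorem}

\begin{proof}
By Proposition \ref{ratner}, any limit $\Phi^a$ is a finite linear combination of automorphic characters of the spinor norm or determinant. A nontrivial such character remains nontrivial on $\HH(\A)$ \cite[\S27.2]{NV}. Since $[G]$ and $[H]$ have the same volume,
\[
\int_{[H]}\Phi^a=\int_{[G]}\Phi^a=\int_\cO a^2\,d\omega .
\]

It remains to control the part of $[H]$ where $\hgt>X$. We thicken using \eqref{smooth} and an open compact subgroup at the finite places. We then fold back to $[G]$, identifying $\HH(F)\backslash\GG(F)$ with the orbit of $e$. This gives
\[
\int_{[H],\ \hgt>X}\Phi_h^a\ll\int_{[G],\ \hgt\gg X}\Phi_h^b(x)\,\Xi(x)\,dx,
\]
where $\Xi(x)$ counts the $v\in\Lambda_x$ with $\langle v,v\rangle=\langle e,e\rangle$ and $\|v\|\ll1$.

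Suppose that such a $v$ exists. The lattice vectors shorter than a small fixed constant span an isotropic subspace orthogonal to $v$. By Witt's theorem, its dimension $k$ is at most $\kappa$. The number of lattice vectors of bounded length is $O(\alpha_k)$, so $\Xi\ll\hgt^\theta$ by \eqref{domcl}. By Theorem \ref{tail}, the last display is $O(X^{\theta-1})$, uniformly in $h$.
\end{proof}

\part{Application to averaged periods}

\section{Orthogonal and unitary groups}

\subsection{The branching measure}
This subsection and the next apply in all three cases. We write representations of $H_R$ as $\sigma_R=\sigma\otimes\sigma'$, with $\sigma$ the component at $\q$. For tempered $\sigma$, the local period is the hermitian form
\[
\cH_\sigma(v)=\sum_{w}\int_H\langle yv,v\rangle\langle w,yw\rangle\,dy ,
\]
where $w$ runs over an orthonormal basis of $\sigma$. It extends linearly to smoothing operators on $\pi$. We define $\cH_{\sigma'}$ in the same way. At a non-tempered component of $\sigma'$, the form is determined only up to a positive scalar \cite[\S20]{NV}, and we fix a measurable choice.

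For $\varphi\in\Pi_R$, let $\mathcal P(\varphi)$ be the spectral measure of $\varphi|_{[H]}\in L^2([H])$. It is a measure on the unitary dual of $H_R$, of total mass $\int_{[H]}|\varphi|^2$. The restriction map disintegrates pointwise on smooth vectors \cite[\S1]{Be}. By multiplicity one, on the set where $\cH_\sigma\otimes\cH_{\sigma'}$ is positive semidefinite and nonzero, there is a unique measure $\cL$ such that
\begin{equation}\label{branch}
d\mathcal P(v\otimes v')=\cH_\sigma(v)\,\cH_{\sigma'}(v')\,d\cL\qquad\text{for all }v,v'.
\end{equation}
A discrete $\Sigma$ with $\Sigma_R$ tempered contributes to $\cL$ an atom of mass $\cL(\Pi,\Sigma)$, the branching coefficient of \cite[\S25.4]{NV}.

\subsection{Truncated spectral expansion}
Let $\cX\subset[\mathfrak h^\wedge]$ be the image of the $\HH$-stable part of $\cO$. It is an open set of infinitesimal characters with no zero eigenvalue, and it carries the normalized affine measure. For $\mu\in\cX$, the fiber $\cO(\mu)$ is an $H$-torsor. We have $\int_\cO a\,d\omega=\int_\cX\int_{\cO(\mu)}a$ \cite[\S17.3]{NV}.

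Let $\hat H^\pi$ be the set of tempered $\sigma$ that are orbit-distinguished, meaning that $\cO_\sigma$ meets the projection of $\cO_\pi$. For a function $k$ on $\cX$, put
\[
S_h(k)=h^d\int_{\sigma\in\hat H^\pi}k(h\lambda_\sigma)\,\cH_{\sigma'}(v')\,d\cL .
\]

Let $k\in C_c^\infty(\cX)$ be real-valued. By \cite[\S30.3]{NV}, there are open sets $\mathcal V\subset\mathfrak g^\wedge$ and $\mathcal W\subset\mathfrak h^\wedge$ with the following properties:
\begin{itemize}
\item $\overline{\mathcal V}$ is compact, consists of stable elements, and projects into $\mathcal W$;
\item $\mathcal V$ meets $\cO(\mu)$ for every $\mu\in\supp k$;
\item for small $h$, the set $\mathcal W$ is disjoint from $h\cO_\sigma$ for every tempered $\sigma\notin\hat H^\pi$.
\end{itemize}
Stable elements are regular. Multiplying a bump function by a function of $[\xi|_{\mathfrak h}]$, we obtain a symbol $a$, supported in $\mathcal V$ and above $\supp k$, with $\int_{\cO(\mu)}a^2=k(\mu)^2$. We call such a symbol \emph{adapted to $k$}.

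By \cite[\S19.3]{NV}, for $\sigma\in\hat H^\pi$ the number $\cH_\sigma(\Op_h(a)^2)$ is, up to $O(h)$, the integral of $a^2$ over the fiber above $(h\lambda_\pi,h\lambda_\sigma)$. These fiber integrals vary smoothly on the stable set, and $h\lambda_\pi=O(h)$. Hence
\begin{equation}\label{relchar}
\cH_\sigma(\Op_h(a)^2)=k(h\lambda_\sigma)^2+O(h)
\end{equation}
for $\sigma\in\hat H^\pi$ with $h\lambda_\sigma$ in a fixed compact subset of $\cX$. By multiplicity one, such $\cH_\sigma$ are positive semidefinite and nonzero for small $h$.

\begin{lemma}\label{spectral}
Assume that $\int_{[H]}\Phi_h^b\ll\log(1/h)$ for all adapted symbols $b$. If $a$ is adapted to $k$, then
\[
S_h(k^2)\leq\int_{[H]}\Phi_h^a+o(1).
\]
Equality holds if $\supp k$ consists of regular infinitesimal characters.
\end{lemma}

\begin{proof}
Let $K\subset\cX$ be a compact neighborhood of $\supp k$. Call $\sigma$ \emph{good} if $\sigma\in\hat H^\pi$ and $h\lambda_\sigma\in K$. Applying \eqref{branch} and \eqref{relchar} to a function that equals $1$ on $K$, we see by positivity that $S_h(1_K)\ll\log(1/h)$. The good $\sigma$ therefore contribute $S_h(k^2)+o(1)$ to $\int_{[H]}\Phi_h^a$. This proves the inequality.

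Now take $K$ to consist of regular elements. Choose $b\in C_c^\infty(\mathcal W)$, supported above the interior of $K$ and equal to $1$ near the projection of $\supp a$. By \cite[\S8.9]{NV},
\[
\Op_h(a)\equiv\Op_h(b)\Op_h(a),
\]
where $\Op_h(b)$ acts through $H$.

We claim that $\Op_h(b)$ has norm $O(h^\infty)$ on every irreducible unitary $\sigma$ that is not good, uniformly in $\sigma$. If $h\lambda_\sigma\notin K$, this is \cite[\S10.3]{NV}. Otherwise $\sigma$ is tempered \cite[\S9.7]{NV} and $h\cO_\sigma$ avoids $\mathcal W$. The claim then follows from the Kirillov formula, as in \cite[\S29.3]{NV}.

Since $\Op_h(b)$ commutes with restriction to $[H]$ and with spectral projections, the $\sigma$ that are not good contribute $O(h^\infty)$.
\end{proof}

\subsection{Main result}
Consider a classical case. Let $\Omega\subset\cX$ and $\Omega'$ be nonempty admissible sets in the sense of \cite[\S31.3]{NV}. Thus both are open and precompact with null boundary, and $\Omega'$ consists of tempered distinguished $\sigma'$ whose components are allowable. Components induced from supercuspidal data are allowable \cite[\S24.3]{NV}. We measure $\Omega'$ with Plancherel measure. Put
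\[
\mathcal S_h=\{\sigma\otimes\sigma':\sigma\in\hat H^\pi,\ h\lambda_\sigma\in\Omega,\ \sigma'\in\Omega'\}.
\]
Let $\mathcal F_h$ be the family of discrete automorphic $\Sigma$, unramified outside $R$, with $\Sigma_R\in\mathcal S_h$.

\begin{theorem}\label{mainA}
Under the assumptions of \S\ref{sec:setting},
\[
\lim_{h\to0}h^d\cL(\mathcal S_h)=\vol(\Omega)\vol(\Omega').
\]
Suppose moreover that $\HH$ is anisotropic, or that there is a finite place at which every member of $\Omega'$ is supercuspidal. Then \eqref{half} holds.
\end{theorem}

\begin{proof}
By Theorem \ref{period} and Lemma \ref{spectral}, we have $\limsup S_h(k^2)\leq\int k^2$, and $S_h(k^2)\to\int k^2$ if the support is regular. The irregular set is closed and null. Approximating $1_\Omega$ from above and below gives $S_h(1_\Omega)\to\vol(\Omega)$. By linearity, for every positive tensor $T'\in\pi'\otimes\overline{\pi'}$,
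\[
h^d\int_{\sigma\in\hat H^\pi,\ h\lambda_\sigma\in\Omega}\cH_{\sigma'}(T')\,d\cL\longrightarrow\vol(\Omega)\tr T'.
\]
Given $\eps>0$, the results of \cite[\S\S24.2, 31.1--31.3]{NV} provide positive tensors $T',T'_+$ with $\tr T'_+\leq\eps$ and $|\tr T'-\vol(\Omega')|\leq\eps$, such that
\[
|1_{\Omega'}(\sigma')-\cH_{\sigma'}(T')|\leq\cH_{\sigma'}(T'_+)\qquad\text{for all unitary }\sigma'.
\]
The first assertion follows.

Under either extra hypothesis, only cusp forms contribute to $\cL(\mathcal S_h)$. It remains to prove the Weyl law $h^d|\mathcal F_h|\to2\vol(\Omega)\vol(\Omega')$. For anisotropic $\HH$, this is \cite[\S31.4]{NV}. The argument there reduces it to the estimate
\begin{equation}\label{trace}
\tr\bigl(f\otimes\phi\mid L^2([H])\bigr)=2f(1)\phi(1)+o(h^{-d}).
\end{equation}
Here $\phi$ is a fixed test function at the finite places, and $f$ is one of the functions built in \cite[\S22.4]{NV}. It satisfies $|f|\leq f(1)\ll h^{-d}$, has derivatives of size $h^{-O(1)}$, and is supported within $h^\delta$ of the identity.

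In the supercuspidal case we project $\phi$ onto the supercuspidal Bernstein components. The kernel $\sum_\gamma(f\otimes\phi)(y_1^{-1}\gamma y_2)$ is then cuspidal. By rapid decay, the region $\hgt>h^{-A}$ is negligible in \eqref{trace} if $A$ is large.

Suppose that some $\gamma\neq1$ contributes at $y_1=y_2=y$. Its characteristic polynomial has bounded denominators and is close to $(X-1)^N$, so $\gamma$ is unipotent. Suitable powers of $\gamma$ give $\gg h^{-\delta}$ disjoint translates of the set of contributing elements, all of which $y$ conjugates into a fixed compact set. On a Siegel set, the number of rational elements with the latter property is $O(\delta_0(y))$, where $\delta_0$ is the modulus character of a minimal parabolic. Haar measure has density $\delta_0^{-1}$ there. So the terms $\gamma\neq1$ contribute $O(h^{\delta-d}\log^{O(1)}(1/h))$, and \eqref{trace} follows.
\end{proof}

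\begin{remark}
Cover $\overline\Omega$ by small sets and use positivity. This gives the weakly subconvex bound $\cL(\Pi,\Sigma)=o(h^{-d})$, uniformly for $\Sigma\in\mathcal F_h$, with no supercuspidality condition.
\end{remark}

\section{General linear groups}

\subsection{Setup and statement}
We now take the linear case, so $d=n(n+1)/2$. Here $R$ may be any finite set containing $\infty$ and the primes where $\Pi$ ramifies. We refer to \cite{Co} for the Rankin--Selberg theory used below.

The group $\GL_m(\R)$ has one regular coadjoint orbit for each infinitesimal character, and its torsors have real points. So $\cX$ consists of all infinitesimal characters with no zero eigenvalue. For the same reason, when $h$ is small, every tempered $\sigma$ with $h\lambda_\sigma$ in a fixed compact subset of $\cX$ lies in $\hat H^\pi$.

Let $N_0\subset\HH$ be the upper triangular unipotent subgroup, and let $\psi$ be the standard character of $\A/\Q$. Unipotent quotients, and $\HH(\Z_p)$ for $p\notin R$, are given volume one. We realize $\Pi_R$ in its Whittaker model, with $\|W\|^2=\int_{N_0\backslash H_R}|W|^2$. This is a constant multiple of the Petersson norm. For generic unitary $\sigma_R$, put
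\[
Z(W,W')=\int_{N_0\backslash H_R}W\,\overline{W'},\qquad\cH_{\sigma_R}(W)=\sum_{W'}|Z(W,W')|^2 ,
\]
where $W'$ runs over an orthonormal basis of the Whittaker model of $\sigma_R$. The inner product on that model is the Kirillov integral, scaled by the constant for which the Whittaker--Plancherel formula holds with the Plancherel measure $d\sigma_R$ \cite[\S2]{BP}. For tempered $\sigma_R$, this agrees with the earlier definition of $\cH_{\sigma_R}$; see \cite[\S18.4]{SV} and \cite[\S4]{Zh}. For such $\sigma_R$, put
\begin{equation}\label{cond}
\log C(\sigma_R)=-\frac{\gamma'}\gamma(\tfrac12,\Pi_R\times\sigma_R^\vee,\psi).
\end{equation}

Let $d\Sigma$ be the spectral measure on the generic part of $L^2([H])$ unramified outside $R$. Let $\ell(\Sigma)$ be the ratio of the squared automorphic norm on $\Sigma_R$ to the squared Whittaker norm. By the Rankin--Selberg integral representation, $\cL$ is the image of the measure $|L^{(R)}(\frac12,\Pi\times\Sigma^\vee)|^2\,d\Sigma/\ell(\Sigma)$. Finally, write
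\[
\mathcal Z(s)=\frac{L^{(R)}(1+s,\Pi\times\Pi^\vee)}{\zeta^{(R)}(N(1+s))}=\sum_{m\geq1}\frac{c_m}{m^s},\qquad
\mathcal Z(s)=\frac{r_{-1}}s+r_0+O(s).
\]

\begin{theorem}\label{mainB}
Let $\Pi_R$ be tempered, and let $v'\in\pi'$. Let $k\in C_c^\infty(\cX)$ be supported on regular elements. Then
\begin{multline*}
\int k(h\lambda_\sigma)\,\cH_{\sigma'}(v')\,\bigl|L^{(R)}(\tfrac12,\Pi\times\Sigma^\vee)\bigr|^2\frac{d\Sigma}{\ell(\Sigma)}\\
=\int k(h\lambda_\sigma)\,\cH_{\sigma'}(v')\bigl(r_{-1}\log C(\sigma_R)+2r_0\bigr)\,d\sigma_R+o(h^{-d}).
\end{multline*}
\end{theorem}

The proof occupies the next three subsections. Fix an adapted symbol $a$. Choose a smooth $w:(0,\infty)\to[0,1]$ that vanishes on $(0,1/2]$ and satisfies $w(z)+w(1/z)=1$. We split $\int_{[H]}\Phi_h^a$ using the weights $w(|\det y|^{\pm1})$. The involution $g\mapsto{}^tg^{-1}$ exchanges the two parts and replaces $\Pi$ by $\Pi^\vee$, so we study the first.

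Let $Y\cong\mathbb G_a^n$ be the unipotent radical of the mirabolic subgroup $Y\rtimes\HH$. For a function $\Phi$ on $[G]$, write $\Phi^Y(y)=\int_{[Y]}\Phi(uy)\,du$.

\subsection{The off-diagonal term}

\begin{lemma}\label{off}
As $h\to0$, we have $\int_{[H]}w(|\det y|)\,|\Phi_h^a(y)-(\Phi_h^a)^Y(y)|\,dy\to0$.
\end{lemma}

\begin{proof}
By Proposition \ref{ratner}, every limit of the $\Phi_h^a$ is $Y(\A)$-invariant. So the integrand tends to zero locally uniformly, and we need only bound the tail.

Fix $M>2N$. In \eqref{smooth}, take $b$ to be $\mathrm O(N)$-invariant, and sum over an orthonormal basis of the $\GL_N(\widehat\Z)$-span of $v'$. We obtain a function $\Psi_h$, invariant under the maximal compact subgroup, that dominates the derivatives of $\Phi_h^a$ of order at most $M$. By Theorem \ref{tail}, $\int\Psi_h\hgt\ll1$.

Fourier expansion on $[Y]$ and integration by parts give
\[
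|\Phi_h^a(y)-(\Phi_h^a)^Y(y)|\ll\Psi_h^Y(y)\sum_{0\neq m\in\Lambda'_y}(1+\|m\|)^{-M},
\]
where $\Lambda'_y\subset\R^n$ is the lattice of row vectors attached to $y$. For $x=uy$, the dual lattice $\Lambda_x^*$ has a primitive vector $z$ with $\|z\|=|\det y|^{-1/N}$ and $\Lambda_x^*/\Z z=\|z\|\Lambda'_y$. In Iwasawa coordinates, Haar measure on $\mathrm{PGL}_N(\A)$ is $|\det y|^{-1}du\,dy\,dk$. After folding, our integral is therefore $\ll\int_{[G]}\Psi_h\Theta$, where
\[
\Theta(x)=\sum_{\substack{z\in\Lambda_x^*\text{ primitive}\\\|z\|\ll1}}\|z\|^{-N}\sum_{0\neq z'\in\Lambda_x^*/\Z z}\Bigl(1+\frac{\|z'\|}{\|z\|}\Bigr)^{-M}.
\]
If $|\det y|\geq1/2$ and $y$ leaves every compact set, then $\hgt(uy)\to\infty$. It thus suffices to prove that $\Theta\ll\hgt^{\theta'}$ for some $\theta'<1$.

For the rest of the proof, $\lambda_k$ and $\alpha_k$ refer to $\Lambda_x^*$; this does not affect \eqref{domlin}. There are $O(\log(2+\hgt))$ dyadic ranges $\|z\|\asymp\rho$ with $\lambda_1\leq\rho\ll1$. Fix one, and let $k$ be maximal with $\lambda_k\leq\rho$. There are $O(\rho^k\alpha_k)$ choices of $z$. A vector $z'$ of length at most $j\rho$, with $j\geq1$, lifts to a lattice vector of length $O(j\rho)$ independent of $z$. There are $O(j^N\rho^k\alpha_k)$ of these, and none unless $j\rho\gg\lambda_2$. So the range contributes
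\[
\ll\rho^{2k-N}\alpha_k^2\min(1,\rho/\lambda_2)^N .
\]
We have $\alpha_k\ll\alpha_2^{k/2}$ for $k\geq2$, and dually $\alpha_k\ll\alpha_{n-1}^{(N-k)/2}$ for $k\leq n-1$. We distinguish three cases.
\begin{itemize}
\item If $k\geq N/2$, the contribution is $\ll\alpha_k^2\ll\alpha_n^2+\alpha_{n-1}^{N/2}$.
\item If $2\leq k<N/2$, then $\rho^{-1}\ll\alpha_2^{1/2}$, and it is $\ll\alpha_2^{N/2}$.
\item If $k=1$, it is $\ll\lambda_1^{-2}\lambda_2^{2-N}$. This is $\ll\alpha_2^{N/2}$ for $N\geq4$, and $\ll\alpha_1\alpha_n$ for $N=3$.
\end{itemize}
By \eqref{domlin}, the contribution is $O(\hgt^\theta)$ in each case.
\end{proof}

\subsection{The diagonal term}
Let $\varphi\in\Pi_R$ have Whittaker function $W$. Parseval on $[Y]$, the mirabolic unfolding and the unramified calculation give
\[
\int_{[H]}w(|\det y|)\,(|\varphi|^2)^Y(y)\,dy=\int_{N_0\backslash H_R}|W(y)|^2\sum_mc_m\,w(|\det y|/m)\,dy .
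\]
The Mellin transform of $w$ is odd, with residue $1$ at the origin. Shifting the contour to $\Re s=-1/4$ shows that
\[
\sum_mc_m\,w(z/m)=r_{-1}\log z+r_0+O(z^{-1/4})\qquad(z>0).
\]
The integral therefore equals
\begin{equation}\label{diag}
r_{-1}\langle\log|\det|\cdot W,W\rangle+r_0\|W\|^2+O\bigl(\bigl\||\det|^{-1/8}W\bigr\|^2\bigr).
\end{equation}
By temperedness, the last norm is finite and continuous on smooth vectors. It factors over the places in $R$. The next lemma disposes of its archimedean factor.

\begin{lemma}\label{det}
We have $h^d\sum_v\||\det|^{-1/8}W_{\Op_h(a)v}\|^2\ll h^{d/4}$, where $v$ runs over an orthonormal basis of $\pi$.
\end{lemma}

\begin{proof}
Let $e^*$ be the last standard row vector, and put
\[
\Delta(\xi)=\det(e^*,e^*\xi,\dots,e^*\xi^n).
\]
This polynomial is homogeneous of degree $d$, and it does not vanish on the stable set \cite[\S14.3]{NV}. Its symmetrization $D$ satisfies $\Ad(p)D=\det(p)D$ for $p$ in the mirabolic subgroup.

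In particular, $D$ commutes with the upper triangular unipotent subgroup of $G$. By uniqueness, composing the Whittaker functional with $D$ multiplies it by a scalar $c$. Hence
\[
W_{Dv}(y)=c\det(y)W_v(y)\qquad(y\in H).
\]
H\"older's inequality now gives $\||\det|^{-1/8}W_{Dv}\|\ll\|Dv\|^{7/8}\|v\|^{1/8}$.

Division by $\Delta$ gives $\Op_h(a)\equiv h^dD\Op_h(b)$, with $b$ bounded in $C_c^\infty$. Both $\Op_h(a)$ and $\Op_h(b)$ have squared Hilbert--Schmidt norm $O(h^{-d})$. We apply the last inequality to the vectors $h^d\Op_h(b)v$, and sum using H\"older's inequality.
\end{proof}

\subsection{Completion of the proof}
The second half of the integral gives \eqref{diag} with $W$ replaced by $\widetilde W(g)=W(w_0\,{}^tg^{-1})$, where $w_0$ is the long Weyl element. The series $\mathcal Z$ is unchanged. The map $W\mapsto\widetilde W$ is unitary, as is its analogue for $\GL_n$.

For tempered $\sigma_R$ and real $\tau$, the local functional equation reads
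\[
Z(|\det|^{-i\tau}\widetilde W,\widetilde{W'})=\pm\gamma(\tfrac12+i\tau,\Pi_R\times\sigma_R^\vee,\psi)\,Z(|\det|^{i\tau}W,W'),
\]
and the gamma factor has modulus one. Differentiate at $\tau=0$, and multiply by the complex conjugate of the identity at $\tau=0$. Then sum over $W'$ and integrate over $\sigma_R$. The Whittaker--Plancherel formula gives
\[
\langle\log|\det|\cdot W,W\rangle+\langle\log|\det|\cdot\widetilde W,\widetilde W\rangle=\int\cH_{\sigma_R}(W)\log C(\sigma_R)\,d\sigma_R .
\]
Together with \eqref{diag} and Lemmas \ref{off} and \ref{det}, this yields
\begin{equation}\label{glperiod}
\int_{[H]}\Phi_h^a=h^d\int\cH_\sigma(\Op_h(a)^2)\,\cH_{\sigma'}(v')\bigl(r_{-1}\log C(\sigma_R)+2r_0\bigr)\,d\sigma_R+o(1).
\end{equation}

Suppose that $a$ is adapted to $k$, and let $K\subset\cX$ be a compact neighborhood of $\supp k$. On the support of the integrand, $\log C(\sigma_R)\ll\log(2+|\lambda_\sigma|)$. If $h\lambda_\sigma\notin K$, then $\cH_\sigma(\Op_h(a)^2)\ll h^M(1+|h\lambda_\sigma|)^{-M}$ for every $M$ \cite[\S19.2]{NV}. The remaining $\sigma$ have Plancherel measure $O(h^{-d})$.

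By \eqref{relchar}, we may thus replace $\cH_\sigma(\Op_h(a)^2)$ by $k(h\lambda_\sigma)^2$ in \eqref{glperiod}. In particular, $\int_{[H]}\Phi_h^a\ll\log(1/h)$, so Lemma \ref{spectral} applies. If $\supp k$ is regular and $h$ is small, every unitary $\sigma$ with $h\lambda_\sigma\in\supp k$ is tempered. We obtain Theorem \ref{mainB} for $k^2$. Every real test function is a difference of two such squares, so the theorem follows.\qed

\subsection{The cuspidal spectrum}\label{sec:cuspidal}
There are two situations in which the left side of Theorem \ref{mainB} may be restricted to cuspidal $\Sigma$.

First, suppose that $v'$ lies in a sum of supercuspidal Bernstein components of $\GL_n(\Q_p)$, for some $p\in R$. Then no Eisenstein series contributes.

Second, let $n=2$ and $R=\{\infty\}$, and let $\Pi$ come from a Hecke--Maass cusp form for $\mathrm{SL}_3(\Z)$. With $T=1/h$, the Eisenstein series contribute
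\[
\ll\iint_{|t_1|,|t_2|\ll T}\frac{|L(\frac12+it_1,\Pi)L(\frac12+it_2,\Pi)|^2}{|\zeta(1+i(t_1-t_2))|^2}\,dt_1\,dt_2 .
\]
Dasgupta, Leung and Young \cite{DLY} proved that $\int_{-T}^T|L(\frac12+it,\Pi)|^2dt\ll T^{4/3+\eps}$. The contribution is therefore $O(T^{8/3+\eps})=o(T^3)$. So both main terms come from the cusp forms alone.

\end{document}
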